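\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetries of ancient non-collapsed solutions]{Ancient non-collapsed solutions to the Ricci flow inherit the rotational symmetries of their asymptotic solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

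\begin{abstract}
We study $\kappa$-solutions of the Ricci flow, in any dimension, whose asymptotic soliton is a product $S^{k_1}\times\dots\times S^{k_q}\times\Sigma'\times\R^m$. We prove that they are invariant under $SO(k_1+1)\times\dots\times SO(k_q+1)$, and hence are multiply warped products. If there is more than one compact factor, the soliton has non-decaying deformations which break this symmetry and do not come from diffeomorphisms. We show that nonnegative curvature excludes them. The proof uses no classification of the high curvature regions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g(t))$, $t\in(-\infty,0]$, be an ancient solution of the Ricci flow
\begin{equation}
\partial_t g=-2\Ric .
\end{equation}
Our aim is to show that, under Perelman's standard assumptions, the rotational symmetries which appear in the limit $t\to-\infty$ are exact symmetries of the solution.

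\begin{definition}
A $\kappa$-solution is a complete, connected, non-flat ancient solution with bounded nonnegative curvature operator which is $\kappa$-noncollapsed on all scales.
\end{definition}

In dimension three, $\kappa$-solutions model all singularities \cite{Pe1,Pe2}, and they were classified in two stages. The first stage is rotational symmetry, due to Brendle \cite{Br}; see also Bamler and Kleiner \cite{BK2}. The second is uniqueness among symmetric solutions. This was proved by Brendle \cite{Br} in the noncompact case. In the compact case it was proved by Daskalopoulos and Sesum \cite{DS} under reflection symmetry and by Brendle, Daskalopoulos and Sesum \cite{BDS} in general, using the asymptotics of \cite{ABDS}.

In higher dimensions, both stages have been carried out for solutions asymptotic to $S^{n-1}\times\R$, see \cite{BN,BDNS,He}. Other cylinders allow more examples, such as Lai's steady solitons \cite{Lai} and Haslhofer's ovals \cite{Has}, and a list in dimension four is conjectured in \cite{Has}. For four-dimensional steady solitons, Fang \cite{Fa} proved $O(3)$-symmetry and Deng \cite{De} obtained the classification. Bamler and Lai \cite{BL} derived fine asymptotics for flows asymptotic to $S^k\times\R^{n-k}$, and classified those $\kappa$-solutions among them whose linear mode dominates. Asymptotics of ovals under a symmetry assumption are found in \cite{DDSZ}. In all these works the asymptotic soliton has a single compact factor.

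In general it has several. Let $\ell$ be the reduced distance from a point $(p_0,0)$, and let $z_\tau$ minimize $\ell(\cdot,-\tau)$. By \cite[11.2]{Pe1}, the rescaled flows $(M,\tau^{-1}g(\tau t),z_\tau)$ subconverge as $\tau\to\infty$ to a non-flat shrinking soliton. By Munteanu and Wang \cite{MW}, its universal cover is
\begin{equation}\label{eq-soliton}
\cS=\Sigma\times\R^m,\qquad g_\cS(t)=|t|\,g_\Sigma+dx^2,
\end{equation}
where $\Sigma$ is a compact simply connected symmetric space with $\Ric=\frac12g_\Sigma$. We call $M$ \emph{asymptotic to $\cS$} if the rescaled flows converge to $\cS$ as $\tau\to\infty$. Write
\[
\Sigma=S^{k_1}\times\dots\times S^{k_q}\times\Sigma',\qquad G=SO(k_1+1)\times\dots\times SO(k_q+1),
\]
where $k_j\ge2$ and $\Sigma'$ is the product of the remaining factors, if there are any. Our main result is the following.

\begin{theorem}\label{thm-main}
Let $(M^n,g(t))$ be a $\kappa$-solution, compact or not, which is asymptotic to $\cS$. Then there is an action of $G$ on $M$ which is isometric for every $g(t)$ and whose principal orbits are $S^{k_1}\times\dots\times S^{k_q}$.
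\end{theorem}

\begin{corollary}\label{cor-warped}
On an open dense subset of $M$ the metric is locally a multiply warped product
\[
g=g_B+\psi_1^2\,g_{S^{k_1}}+\dots+\psi_q^2\,g_{S^{k_q}} .
\]
The functions $\psi_j$ are concave on $B$, and $\langle\nabla\psi_i,\nabla\psi_j\rangle\le0$ for $i\ne j$. If the curvature operator is positive, then $q\le\dim B+1$.
\end{corollary}

The proof follows Brendle's strategy \cite{Br}: we evolve approximate Killing fields and show that they improve. There are two obstacles to this.

The first is that, with two or more compact factors, \emph{the linearized statement is false}. Let $Y$ be a first eigenfunction on the first factor of $S^{k}\times S^{k'}\times\R^m$. Then $Y g_{S^{k'}}$ is an eigentensor of the linearized rescaled flow with eigenvalue $\frac{k-2}{2(k-1)}\ge0$. It is not rotationally invariant, and it is not a Lie derivative. We exclude such modes by showing that the curvature of planes mixing two factors is too small to carry them without becoming negative.

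The second obstacle is the region of high curvature. In dimension three it is treated with the Anderson--Chow estimate \cite{AC} and the known structure of the caps. In our generality neither is available, and we replace both by the following result.

\begin{theorem}\label{thm-vanishing}
Given $n$ and $\kappa$ there is $\eps_0>0$ with the following property. Let $(N^n,g(t))$, $t\le0$, be a complete ancient solution with $\Rm\ge0$ and $R\le1$ which is $\kappa$-noncollapsed on all scales. Let $\zeta$ be a locally Lipschitz function with $|\nabla\zeta|\le1$ and $(\partial_t-\Delta)\zeta\ge\frac16$ in the sense of distributions. If $h$ solves the Lichnerowicz heat equation and $|h|\le e^{\eps\zeta}$ for some $0<\eps\le\eps_0$, then $h=0$.
\end{theorem}

The idea of deducing a weighted estimate from a vanishing theorem by blow-up is due to Bamler and Kleiner \cite{BK1}, in dimension three. The proof of Theorem \ref{thm-vanishing} borrows two devices from probability, the last exit decomposition and Khas'minskii's lemma, both in analytic form.

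Theorem \ref{thm-main} is the first stage of a classification, and we do not prove uniqueness. We also do not treat asymptotic solitons which are nontrivial quotients of $\cS$, and we make no claim about the symmetries of $\Sigma'$.

Section \ref{sec-outline} fixes notation and states the improvement step. Section \ref{sec-parabolic} treats the region where the flow is close to $\cS$, and Section \ref{sec-outer} treats its complement. Theorem \ref{thm-main} is proved in Section \ref{sec-conclusion}. The appendix contains two a priori bounds.

\section{Outline of the proof of Theorem \ref{thm-main}}\label{sec-outline}

\subsection{The reduced distance}
Write $\tau=-t$ and $\Box=\partial_t-\Delta$. On a complete ancient solution with bounded nonnegative curvature operator we have
\begin{equation}\label{eq-ell}
|\nabla\ell|^2+R\le\frac{3\ell}\tau,\qquad |\partial_t\ell|\le\frac{2\ell}\tau,\qquad \Box\ell\ge\frac{\ell-n/2}\tau ,
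\end{equation}
the last in the sense of distributions. Moreover $\ell(y,t)\ge c\,d_t(y,z_\tau)^2/\tau-C$. See \cite[Section 7]{Pe1} and \cite[Chapter 9]{MT}. By \eqref{eq-ell}, at the scale $(\tau/(1+\ell))^{1/2}$ the curvature is bounded and $\ell$ varies by a bounded amount. We use interior parabolic estimates at this scale.

For $\tau\le\tau_1$ put $\tilde\ell=(\tau/\tau_1)^{1/2}\ell$. Then \eqref{eq-ell} gives
\begin{equation}\label{eq-super}
\Box\tilde\ell\ge\Big(\frac\tau{\tau_1}\Big)^{1/2}\frac{\ell-n}{2\tau},\qquad
\Box e^{b\tilde\ell}\ge-\frac n\tau\, e^{b\tilde\ell}\quad\text{for }0<b\le\tfrac16 .
\end{equation}

Under the convergence to $\cS$, the function $\ell$ tends to $|x|^2/(4|t|)+\text{const}$, which we also denote by $\ell$. Choose $\gamma(\tau)\to0$ slowly. A \emph{$\tau$-chart} is an embedding $\Phi$ of $\{|x|\le\gamma^{-1}\}\subset\cS$ into $M$ under which $\tau^{-1}g(-\tau)$ is $\gamma$-close to $g_\cS(-1)$ in $C^{[1/\gamma]}$ and the two functions $\ell$ are $\gamma$-close. Such charts exist for large $\tau$. They are unique up to errors $o(1)$ and isometries of $\cS$ preserving $\ell$.

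\subsection{The linear equations}
Let $D_t$ be the time derivative in an evolving orthonormal frame, and let $\Rm(h)_{ij}=R_{ikjl}h_{kl}$. The Lichnerowicz heat equation is
\begin{equation}\label{eq-lich}
\cP h:=D_th-\Delta h-2\Rm(h)=0 .
\end{equation}
The sectional curvature is nonnegative, so $h\ge0$ implies $\Rm(h)\ge0$. Hence $\cP$ satisfies the maximum principle for tensors. Solutions of \eqref{eq-lich} satisfy $\Box|h|\le2R|h|$, and
\begin{equation}\label{eq-gRic}
\cP\,\Ric=0,\qquad \cP g=-2\Ric .
\end{equation}
If a vector field evolves by
\begin{equation}\label{eq-X}
\partial_tX=\Delta X+\Ric(X),
\end{equation}
then $\Box|X|\le0$ and $L_Xg$ solves \eqref{eq-lich}, see \cite{Br}.

\subsection{Approximate symmetries}
Fix $\eps=\min\{\eps_0,\frac1{12}\}$. Regard $\fg=\mathrm{Lie}(G)$ as an algebra of Killing fields on $\cS$, normed by minus its Killing form. Let $K$ bound the length, for $g_\cS(-1)$, of the fields $\xi\in\fg$ of norm one.

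\begin{definition}\label{def-adm}
Let $\xi\mapsto X_\xi$ be a linear map from $\fg$ to vector fields on $M$ which are bounded together with all covariant derivatives. We call $X$ \emph{$\delta$-admissible at scale $\tau$} if, at time $-\tau$ and for all $|\xi|\le1$,
\begin{enumerate}
\item[(a)] $|X_\xi|\le2K\sqrt\tau\,e^{\eps\ell}$ on $M$;
\item[(b)] $|\Phi^*X_\xi-\xi|\le\delta$ on $\{|x|\le1\}$, for some $\tau$-chart $\Phi$ independent of $\xi$.
\end{enumerate}
The \emph{defect} of $X$ is $\sup_{|\xi|\le1}\sup_Me^{-\eps\ell}\,|L_{X_\xi}g(-\tau)|$.
\end{definition}

\begin{proposition}\label{prop-improve}
There are $A>1$ and $\delta_0>0$ such that for each $\delta\le\delta_0$ there are $\tau_*$ and $\eta_*>0$ with the following property. Let $\tau\ge\tau_*$ and $0<\eta\le\eta_*$. Suppose that some map is $\delta$-admissible at scale $\tau$ with defect at most $\eta$. Then some map is $\delta$-admissible at scale $\tau/A$ with defect at most
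\begin{enumerate}
\item[(i)] $A^{1/2}\eta$ in every case;
\item[(ii)] $\eta/2$ if $\eta\ge\tau^{-3/4}$.
\end{enumerate}
\end{proposition}

Going backward in time, (i) prevents a positive defect from decaying faster than $\tau^{-1/2}$. Then (ii) applies and forces it to grow, which is impossible. Hence the defect vanishes.

\subsection{The two regions}
In the \emph{parabolic region}, where $\ell$ is bounded, the flow is close to $\cS$ and we use the spectrum of the linearized equation. The growing modes which are $G$-invariant are removed by taking commutators of the $X_\xi$. Those which are Lie derivatives are removed by correcting $X_\xi$. The remaining ones grow more slowly than $A^{1/2}$, which gives (i). They are absent when $\eta\ge\tau^{-3/4}$, which gives (ii).

In the \emph{outer region}, where $\ell$ is large, we show that the exponent in the weight $e^{\eps\ell}$ improves with time. This makes the outer region negligible.

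\section{The parabolic region}\label{sec-parabolic}

On $\cS$ the curvature operator is parallel, and its range is the holonomy algebra $\fh$. Its kernel is the sum of three parallel subbundles,
\begin{equation}\label{eq-blocks}
\fn:=\ker\Rm\cap\Lambda^2T\Sigma,\qquad T\Sigma\wedge\R^m,\qquad\Lambda^2\R^m .
\end{equation}
Note that $\fn$ contains $e\wedge e'$ whenever $e$ and $e'$ are tangent to different factors of $\Sigma$. Let $\Rm'(h)$ be the linearization of the $(0,4)$ curvature tensor in the direction $h$. We call $h$ \emph{flat on $\fn$} if $\Rm'(h)(\omega,\omega)=0$ for all $\omega\in\fn$.

\subsection{The linear equation on the soliton}
In self-similar variables, with time $s=-\log|t|$, equation \eqref{eq-lich} on $\cS$ becomes
\[
\partial_sh=\cL h,\qquad\cL=\Delta_f+2\Rm,\qquad\Delta_f=\Delta-\tfrac12x\cdot\nabla .
\]
The operator $\cL$ is self-adjoint with discrete spectrum on $L^2(e^{-|x|^2/4})$, whose norm we denote by $\|\cdot\|$. It commutes with $G$. If $h$ has eigenvalues $h_i$, then
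\[
2\langle\Rm(h),h\rangle=2\sum_{i,j} R_{ijij}h_ih_j\le2\sum_i\Ric_{ii}h_i^2\le|h|^2,
\]
so $\cL\le1$.

\begin{lemma}\label{lem-spectrum}
Let $S=S^{k}$ be one of the spherical factors, and write $\Sigma=S\times\Sigma''$. Let $\cL h=\lambda h$ with $\lambda\ge0$, and suppose that $h\neq0$ has zero average over $SO(k+1)$. Then $\lambda<\frac12$ and
\begin{equation}\label{eq-mode}
h=\sum_{a=0}^kY_a\,(c_a\,g_S+\sigma_a).
\end{equation}
Here the $Y_a$ are a basis of first eigenfunctions of $S$, the $c_a$ are constants, and the $\sigma_a$ are symmetric tensors on $\Sigma''$. If $h$ is flat on $\fn$, then all $\sigma_a$ vanish, and $h=L_Wg$ for a conformal gradient field $W$ on $S$.
\end{lemma}

\begin{proof}
The first two nonzero eigenvalues of $-\Delta_S$ are $\mu=\frac k{2(k-1)}>\frac12$ and $\frac{k+1}{k-1}>1$. Nonconstant eigenfunctions of $-\Delta_f$ on $\Sigma''\times\R^m$ have eigenvalue at least $\frac12$. The operator $\cL$ preserves each of the following four types of tensors.

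On multiples $Fg_S$ it acts as $\Delta_f+1$, so $\lambda\ge0$ forces $F$ to be a combination of the $Y_a$. On trace-free tensors tangent to $S$ it acts as $\Delta_f-\frac1{k-1}$, which is negative. On tensors with exactly one index tangent to $S$ it acts as $\Delta_f$, which is negative because $S$ has no parallel one-forms.

Finally, on tensors tangent to $\Sigma''\times\R^m$ it acts as $\Delta_S+\cL''$, where $\cL''\le1$ is the corresponding operator on $\Sigma''\times\R^m$. So only the $Y_a$ occur, multiplied by eigentensors of $\cL''$ with eigenvalue at least $\mu>\frac12$. Such eigentensors have no index tangent to $\R^m$, since $\cL''\le0$ on those components. They are independent of $x$, since a nonconstant Hermite polynomial lowers the eigenvalue by at least $\frac12$. This proves \eqref{eq-mode} and $\lambda\le1-\mu$.

For unit vectors $e\in TS$ and $e'\in T\Sigma''$ we have
\[
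\Rm'(h)(e\wedge e',e\wedge e')=-\frac12\sum_a\nabla^2Y_a(e,e)\,\sigma_a(e',e')=\frac\mu{2k}\sum_aY_a\,\sigma_a(e',e').
\]
If this vanishes, then $\sigma_a=0$. It remains to note that $L_{\nabla Y_a}g=-\frac{2\mu}kY_a\,g_S$.
\end{proof}

\begin{lemma}\label{lem-linear}
There are constants $\lambda_0>0$, $\lambda_1<\frac12$ and $C$ such that the following holds for all $A\ge2/\eps$. Let $h$ solve \eqref{eq-lich} on $\cS\times[-\frac12,-\frac1A]$, with $|h|=O(e^{\ell/4})$, with zero average over $G$, and with $\|h(-\frac12)\|\le1$. Then
\[
|h|\le CA^{\lambda_1}e^{\eps\ell}\quad\text{at time }-1/A .
\]
If $h$ is flat on $\fn$ at all times, then there is a sum $W$ of conformal gradient fields on the spherical factors, depending linearly on $h$, such that
\[
|h-L_Wg|\le CA^{-\lambda_0}e^{\eps\ell}\quad\text{at time }-1/A .
\]
\end{lemma}

\begin{proof}
We first convert $L^2$ bounds into pointwise bounds. On $\cS$ we have $\Box|h|\le|h|/|t|$. Represent $|h|$ by the heat kernel from time $t/\eps$ to time $t$, and apply the Cauchy--Schwarz inequality with respect to the Gaussian weight at time $t/\eps$. The Euclidean part of the kernel contributes the factor $C\exp\frac{\eps|x|^2}{4(1+\eps)|t|}$, and the part on $\Sigma$ is bounded. Hence
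\begin{equation}\label{eq-pointwise}
|h(\cdot,t)|\le C\,\|h(t/\eps)\|\,e^{\eps\ell}.
\end{equation}

Expand $h=\sum_\lambda e^{\lambda s}h_\lambda$. Each $h_\lambda$ has zero $G$-average, so it is a sum of eigentensors each of which has zero average over one factor of $G$. By Lemma \ref{lem-spectrum} only eigenvalues $\lambda<\frac12$ occur. As the spectrum is discrete, \eqref{eq-pointwise} gives the first claim.

Now let $h$ be flat on $\fn$. This linear condition is unchanged by the self-similar rescaling and commutes with $G$. Testing it against a compactly supported section gives a Dirichlet series in $s$ which vanishes on an interval. So every $h_\lambda$ is flat on $\fn$, and so are its projections under $G$. By Lemma \ref{lem-spectrum}, the part of $h$ with $\lambda\ge0$ has the form $L_Wg$. Apply \eqref{eq-pointwise} to the remaining part.
\end{proof}

\subsection{The curvature on $\fn$}
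We now return to the solution $M$. The next result is the reason why the modes $Y_a\sigma_a$ do not occur.

\begin{proposition}\label{prop-null}
Let $\tau_i\to\infty$, and use $\tau_i$-charts to identify larger and larger parts of $M$ with parts of $\cS$. After passing to a subsequence, for almost every $y\in\cS$ and every unit $\omega\in\fn_y$ there are bivectors $\omega_i\to\omega$ at $y$ such that the curvature tensor of $\tau_i^{-1}g(-\tau_i)$ satisfies
\[
\Rm(\omega_i,\omega_i)\le C\tau_i^{-4/5}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a linear inequality.}
In the region under consideration, each eigenvalue of $\tau\Rm$ is either close to zero or bounded away from zero. Let $P$ be the spectral projection onto the small ones, and put
\[
T=P\,\Rm\,P\ge0,\qquad\Rm_0=\Rm-T\ge0 .
\]
In the notation of \cite{BW} we have $D_t\Rm=\Delta\Rm+2(\Rm^2+\Rm\#\Rm)$. The product $\#$ of nonnegative operators is nonnegative, so $\Rm\#\Rm\ge2\Rm_0\#T$. Since $P\Rm_0=0$,
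\[
P(D_t\Rm_0)P=0,\qquad P(\Delta\Rm_0)P=2\sum_iP(\nabla_iP)\Rm_0(\nabla_iP)P\ge0 .
\]
Regard $T$ as an endomorphism of the range of $P$, with the induced connection. Then $P(\Delta T)P=\Delta^PT-ZT-TZ$, where $Z=\sum_iP(\nabla_iP)(\nabla_iP)P$. Therefore $T$ is a supersolution of the linear system
\begin{equation}\label{eq-S}
(D^P_t-\Delta^P)S=4P(\Rm_0\#S)P-ZS-SZ .
\end{equation}
This system preserves nonnegativity.

On $\cS$ we have $Z=0$ and $\Rm_0=\Rm$. Let $\Pi$ be the projection onto one of the bundles in \eqref{eq-blocks}. These bundles, and $\fh$ itself, are invariant under brackets with $\fh$. Hence $\Rm\#\Pi$ is the corresponding block of $\Rm\#I=\Ric\wedge\mathrm{id}-\Rm$, see \cite[Lemma 2.1]{BW}. Since $\tr((\Rm\#S)\Pi)=\tr((\Rm\#\Pi)S)$, solutions of \eqref{eq-S} on $\cS$ satisfy
\begin{equation}\label{eq-rates}
\Box\tr(\Pi S)=\frac{\beta}{|t|}\tr(\Pi S),
\end{equation}
where $\beta=2,1,0$ for the three bundles in \eqref{eq-blocks}, in that order. From now on $\Pi$ is the projection onto $\fn$.

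\smallskip
\emph{Step 2: growth.}
Fix $r\ge1$ and a small $\theta>0$. We say that a number $\mathsf m>0$ \emph{occurs at scale $\tau$} if, in a $\tau$-chart, there is a measurable section $S$ on $\{|x|\le r\}$ with
\[
0\le S\le T(\cdot,-\tau),\qquad|\tau S|\le\mathsf m,\qquad\int\tr(\Pi\,\tau S)\ge\theta\,\mathsf m .
\]
The integral is taken with respect to $g_\cS(-1)$. We claim that there is $B=B(r,\theta)$ such that, for all large $\tau$, if $\mathsf m$ occurs at scale $\tau$ then some $\mathsf m'\ge B^{9/10}\mathsf m$ occurs at scale $\tau/B$.

Solve \eqref{eq-S} on $\{|x|\le10r\}$ with zero boundary values and with initial data $S$, extended by zero. The solution stays between $0$ and $T$. Suppose that the claim fails along a sequence of scales tending to infinity. Rescale so that the initial time is $-1$, and divide the solutions by $\mathsf m$. A subsequence converges, smoothly for $t>-1$, to a nonnegative solution $S$ on $\cS$. Its initial data are bounded by $1$, and $I:=\int\tr(\Pi S(-1))\ge\theta$.

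By \eqref{eq-rates} and the two-sided bounds for the Dirichlet heat kernel, at time $t=-1/B$ and on $\{|x|\le r/\sqrt B\}$ we have
\[
cBI\le|t|\tr(\Pi S)\le CBI,\qquad|t|\tr((1-\Pi)S)\le C .
\]
Here $c$ and $C$ depend on $r$, but not on $B\ge2$ or $\theta$. If $B\theta\ge1$, it follows that $|tS|\le C'BI$ there. So, far out in the sequence, $\mathsf m'=2C'BI\,\mathsf m$ occurs at scale $\tau/B$, provided that $\theta$ is smaller than a constant depending only on $r$ and $\cS$. For large $B$ we have $\mathsf m'\ge B^{9/10}\mathsf m$. This contradiction proves the claim.

\smallskip
\emph{Step 3: conclusion.}
Since $\tau T$ is bounded, every number that occurs is at most $C(r,\theta)$. Iterating Step 2 down to a fixed scale shows that every number which occurs at a large scale $\tau$ is at most $C(r,\theta)\,\tau^{-9/10}$.

Let $Q$ be the spectral projection of $\tau T$ onto the eigenvalues $\ge\tau^{-4/5}$. Then $\tau^{-4/5}Q\le\tau T$. For large $\tau$ the number $\tau^{-4/5}$ does not occur, so $\int_{|x|\le r}\tr(\Pi Q)<\theta$. As $r$ and $\theta$ are arbitrary, $Q\Pi\to0$ almost everywhere along a subsequence. Now take $\omega_i=(P-Q)\omega$.
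\end{proof}

\section{The outer region}\label{sec-outer}

Let $\cC$ be the class of $n$-dimensional flows in Theorem \ref{thm-vanishing}, including the flat ones. With base points, $\cC$ is compact in the smooth topology. For a flow in $\cC$, let $E(t,s)$ and $E^\flat(t,s)$ be the solution operators, on bounded tensors, of
\[
\cP h=0\qquad\text{and}\qquad\cP h=-R^2h .
\]
Both preserve nonnegativity. By \eqref{eq-gRic} we have the exact formula
\begin{equation}\label{eq-Eg}
E(t,s)g=g+2(t-s)\Ric .
\end{equation}

\subsection{The damped equation}
Let $u$ and $v$ solve $\Box u=-R^2u$ and $\Box v=R^2$, with $u=1$ and $v=0$ at time $s$. Lemma \ref{lem-A1} and $R\le1$ give $v\le C(n)$. Since $\Box e^{-v}\le-R^2e^{-v}$, we get $u\ge e^{-v}\ge c_0$ for some $c_0=c_0(n)>0$. As $(\cP+R^2)(ug)=-2u\Ric\le0$, it follows that
\begin{equation}\label{eq-c0}
E^\flat(t,s)g\ge c_0\,g,\qquad\text{and so}\qquad E^\flat(t,s)g\ge c_0\,E^\flat(t,s')g\quad\text{for }s\le s'\le t .
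\end{equation}

\begin{lemma}\label{lem-gain}
For every $\Lambda$ there is $L=L(n,\kappa,\Lambda)$ such that $E^\flat(t,s)g\ge\Lambda\,\Ric(t)$ for every flow in $\cC$, whenever $t-s\ge L$.
\end{lemma}

\begin{proof}
It suffices to find, for each pointed flow $(N,y)$ in $\cC$, some $L$ with
\begin{equation}\label{eq-open}
c_0\,E^\flat(0,-L)g>\Lambda\,\Ric\quad\text{at }(y,0).
\end{equation}
Indeed, \eqref{eq-open} is an open condition on the compact space of pointed flows, so finitely many values of $L$ suffice. We then conclude by \eqref{eq-c0}.

We may assume that $N$ is simply connected. Its de Rham decomposition $g=\sum_ag_a$ is independent of time \cite{Ko2}. The tensor $E^\flat(t,-L)g$ is the sum of the tensors $H_a=E^\flat(t,-L)g_a$, and $H_a$ is tangent to the factor $N_a$. As in \eqref{eq-c0}, $H_a\ge c_0g_a$. This gives \eqref{eq-open} on the flat factor. For an irreducible non-flat factor, we show that the smallest eigenvalue of $H_a(y,0)$ tends to infinity with $L$.

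The trace satisfies
\[
(\Box+R^2)\tr H_a=2\langle\Ric,H_a\rangle\ge2c_0R_a ,
\]
where $R_a$ is the scalar curvature of $N_a$. Fix a point $(y',t')$. Let $\nu_\tau$ and $\nu^\flat_\tau$ be the conjugate kernel measures of $\Box$ and $\Box+R^2$ based there, at time $t'-\tau$. Then $\nu^\flat_\tau\le\nu_\tau$, and $\nu^\flat_\tau$ has mass at least $c_0$. By Lemma \ref{lem-A2} there is $c>0$ such that $\nu_\tau(\{R_a<c/\tau\})\le c_0/2$ for all large $\tau$. Thus $\int R_a\,d\nu^\flat_\tau\ge cc_0/(2\tau)$, which is not integrable in $\tau$. By Duhamel's formula, $\tr H_a(y',t')\to\infty$ as $L\to\infty$.

For a unit vector $w\in T_yN_a$ we have
\[
H_a(y,0)(w,w)=\int_N\langle\Theta_w,H_a\rangle\,d\mathrm{vol}\quad\text{at time }-1 .
\]
Here $\Theta_w\ge0$ is the solution of the adjoint system with final data $w\otimes w\,\delta_y$. By Hamilton's strong maximum principle \cite[Lemma 8.2]{Ha}, its null space in $TN_a$ is parallel. Since $N_a$ is irreducible, $\Theta_w$ is positive definite on $TN_a$. So on a fixed ball $\Theta_w\ge c\,g_a$, uniformly in $w$. Fatou's lemma finishes the proof.
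\end{proof}

Duhamel's formula gives
\[
E(t,s)g=E^\flat(t,s)g+\int_s^tE(t,t')\big[R^2E^\flat(t',s)g\big]\,dt' .
\]
Take $s=t-\tau_1-L$, and use \eqref{eq-Eg}, Lemma \ref{lem-gain} and $\Ric\le g$. We obtain
\[
\Lambda\int_0^{\tau_1}E(t,t-\tau)[R^2\Ric]\,d\tau\le(1+2L+2\tau_1)\,g\qquad\text{for all }\tau_1\ge0 .
\]
Multiplying by $\lambda e^{-\lambda\tau_1}$ and integrating in $\tau_1$ yields
\begin{equation}\label{eq-resolvent}
\int_0^\infty e^{-\lambda\tau}E(t,t-\tau)[R^2\Ric]\,d\tau\le\frac3{\Lambda\lambda}\,g\qquad\text{for }0<\lambda\le\frac1{1+2L}.
\end{equation}
The point is that $\Lambda$ can be taken arbitrarily large.

\subsection{Proof of Theorem \ref{thm-vanishing}}
Put $\delta=10^{-3}$, $\Lambda=12\delta^{-3}$ and $b=\frac1{12}$. Define $\alpha>0$ and $\theta=\frac1{1+\alpha}$ by $\eps=b(1-\theta)$. Choose $\eps_0$ so small that \eqref{eq-resolvent} applies with $\lambda=\alpha\delta$. Fix an initial time $s$.

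\smallskip
\emph{Step 1: a strict supersolution.}
With $C_*=4/\lambda$, set
\[
H_0(t)=g+2(t-s)\Ric+2\alpha\delta^{-2}C_*\int_s^te^{\lambda(t'-s)}E(t,t')[R^2\Ric]\,dt' .
\]
By \eqref{eq-resolvent} the last term is at most $\frac12C_*e^{\lambda(t-s)}g$, and the same bound holds for the sum of the first two. So $g\le H_0\le C_*e^{\lambda(t-s)}g$. For unit vectors $w$ it follows that
\[
\cP H_0(w,w)=2\alpha\delta^{-2}C_*e^{\lambda(t-s)}R^2\Ric(w,w)\ge2\alpha\delta^{-2}R^2\,\Ric(w,w)\,H_0(w,w).
\]
Considering the cases $R\ge\delta$ and $R<\delta$ shows that $\delta+\delta^{-2}R^2\Ric(w,w)\ge\Ric(w,w)$. Hence $H=e^{2\alpha\delta(t-s)}H_0$ satisfies $H(s)=g$ and
\begin{equation}\label{eq-H}
\cP H(w,w)\ge2\alpha\,\Ric(w,w)\,H(w,w),\qquad g\le H\le C_*e^{3\alpha\delta(t-s)}g .
\end{equation}

\smallskip
\emph{Step 2: a H\"older inequality.}
Let $U$ solve the heat equation with $U(s)=e^{b\zeta}$. We claim that for unit vectors $w$,
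\begin{equation}\label{eq-holder}
h(w,w)\le F(w):=H(w,w)^\theta\,U^{1-\theta}.
\end{equation}
This holds at time $s$. Solutions of \eqref{eq-lich} with at most exponential growth in space are determined by their initial data. So by approximation we may replace $h$ by a solution whose data at time $s$ are compactly supported. It has Gaussian decay, while $F$ decays at most exponentially.

If \eqref{eq-holder} fails, then for some $\gamma>0$ there is a first time at which $h(w,w)=(1+\gamma)e^{\gamma(t-s)}F(w)$, for some unit vector $w$ at some point. Let $\mu$ be the value of $U/H(w,w)$ there, and consider the tensor
\[
\Psi=\theta\mu^{1-\theta}H+(1-\theta)\mu^{-\theta}U\,g .
\]
By Young's inequality $\Psi\ge F$ on all unit vectors, with equality for the chosen vector. For that vector, \eqref{eq-gRic} and \eqref{eq-H} give
\[
\cP\Psi(w,w)\ge2\,\Ric(w,w)\,F(w)\,\big(\theta\alpha-(1-\theta)\big)=0 .
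\]
So $(1+\gamma)e^{\gamma(t-s)}\Psi-h$ is nonnegative up to the first time, has $w$ as a null vector, and $\cP$ applied to it is positive on $w$. This contradicts the maximum principle and proves \eqref{eq-holder}.

\smallskip
\emph{Step 3: conclusion.}
We have $\Box e^{b\zeta}\ge b(\frac16-b)e^{b\zeta}=\frac1{144}e^{b\zeta}$, and hence $U\le e^{-(t-s)/144}e^{b\zeta}$. Apply \eqref{eq-holder} to $\pm h$. Using \eqref{eq-H} and $\theta\alpha=1-\theta$, we obtain
\[
|h(w,w)|\le C_*\exp\Big((1-\theta)\big(3\delta-\tfrac1{144}\big)(t-s)\Big)\,e^{\eps\zeta}.
\]
Since $3\delta<\frac1{144}$, letting $s\to-\infty$ gives $h=0$. \qed

\subsection{The weighted estimate}

\begin{proposition}\label{prop-weighted}
For every $A>1$ there is $C_A$ such that the following holds for all large $\tau_1$. Let $h$ be a bounded solution of \eqref{eq-lich} on $M\times[-\tau_1,-\tau_1/A]$ with $|h|\le e^{\eps\ell}$ at time $-\tau_1$. Then $|h|\le C_Ae^{\eps\tilde\ell}$, where $\tilde\ell=(\tau/\tau_1)^{1/2}\ell$.
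\end{proposition}

\begin{proof}
Otherwise there are $\tau_{1,i}\to\infty$ and solutions $h_i$ with $\sup e^{-\eps\tilde\ell}|h_i|=1$, for which the supremum over the initial time slice tends to zero. Choose points $(y_i,-\tau_i)$ where $e^{-\eps\tilde\ell}|h_i|\ge\frac12$, and let $\ell_i$ be the value of $\ell$ there.

Suppose first that $\ell_i$ is bounded, and fix a large $L$. For large $i$ we have $R\le n/\tau$ on $\{\ell\le L\}$, by the convergence to $\cS$. On this set we compare $|h_i|$ with multiples of $\tau^{-3n}e^{2\eps\tilde\ell}$, using \eqref{eq-super}. This gives
\[
|h_i|\le\big(o(1)+e^{-\eps L/\sqrt A}\big)A^{3n}e^{2\eps\tilde\ell}.
\]
For large $L$ this contradicts the choice of $y_i$.

So we may assume that $\ell_i\to\infty$. Rescale the flow about $(y_i,-\tau_i)$ by the factor $3\ell_i/\tau_i$, and put $\zeta_i=(\tau/\tau_i)^{1/2}\ell-\ell_i$. By \eqref{eq-ell}, $\ell/\ell_i\to1$ and $\tau/\tau_i\to1$ on bounded sets. By \eqref{eq-ell} and \eqref{eq-super}, a subsequence converges to a flow in $\cC$, and $\zeta_i$ converges locally uniformly to a Lipschitz function $\zeta$ with $|\nabla\zeta|\le1$ and $\Box\zeta\ge\frac16$.

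Divide $h_i$ by the value of $e^{\eps\tilde\ell}$ at the base point. The resulting solutions have norm at least $\frac12$ at the base point. They are bounded by $e^{\eps_i\zeta_i}$, where $\eps_i=\eps(\tau_i/\tau_{1,i})^{1/2}\in[\eps/\sqrt A,\eps]$, and their initial values tend to zero on bounded sets.

If the rescaled time elapsed since $-\tau_{1,i}$ stays bounded, then the maximum principle for $\Box|h|\le2R|h|$ on large balls shows that the value at the base point tends to zero, a contradiction. Otherwise a subsequence converges to a nonzero ancient solution, which contradicts Theorem \ref{thm-vanishing}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-conclusion}

\subsection{Proof of Proposition \ref{prop-improve}}
We choose $A\ge\max\{25,2/\eps\}$ large, and then $\delta$ small. Constants $C$ depend on neither, and constants $C_A$ do not depend on $\delta$.

Suppose that the statement fails for sequences $\tau_i\to\infty$ and $\eta_i\to0$, with admissible maps $X^i$. We may assume that the same item, (i) or (ii), fails for all $i$. Rescale so that $-\tau_i$ becomes the time $-1$, and use the charts of Definition \ref{def-adm}(b). Throughout, $|\xi|\le1$.

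\smallskip
\emph{Step 1: evolution.}
Evolve $X^i_\xi$ by \eqref{eq-X} up to time $-1/A$, and put $h^i_\xi=L_{X^i_\xi}g$. We bound $X^i_\xi$ by \eqref{eq-super} and $h^i_\xi$ by Proposition \ref{prop-weighted}. With interior estimates, we get at time $-1/A$
\begin{equation}\label{eq-outer}
|X^i_\xi|+|\nabla X^i_\xi|+\eta_i^{-1}\big(|h^i_\xi|+|\nabla h^i_\xi|\big)\le C_A(1+\ell)^{1/2}e^{\eps\ell/5}\quad\text{on }M .
\end{equation}
Along a subsequence, $\eta_i^{-1}h^i_\xi$ converges smoothly for $t>-1$ to a solution $h_\xi$ of \eqref{eq-lich} on $\cS$. Proposition \ref{prop-weighted}, applied with $A=2$, gives
\begin{equation}\label{eq-half}
|h_\xi|+|\nabla h_\xi|\le C(1+\ell)^{1/2}e^{\eps\ell}\quad\text{at time }-\tfrac12 .
\end{equation}

The fields $X^i_\xi$ converge to a Killing field $X_\xi$ of $\cS$. By \eqref{eq-X} it is independent of time, so it is the weak limit of the initial data. The Killing algebra of $\cS$ is a direct sum of ideals $\fg\oplus\fg'$. By Definition \ref{def-adm}(b),
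\[
X_\xi=\xi+a(\xi)+b(\xi),\qquad a:\fg\to\fg,\quad b:\fg\to\fg',\quad|a|+|b|\le C\delta .
\]

\smallskip
\emph{Step 2: commutators.}
Let $e_p$ be an orthonormal basis of $\fg$, so that $\sum_p[e_p,[e_p,\xi]]=-\xi$. At time $-1/A$ define
\[
\bar X^i_\xi=-\sum_p\big[X^i_{e_p},X^i_{[e_p,\xi]}\big].
\]
Then
\[
L_{\bar X^i_\xi}g=-\sum_p\Big(L_{X^i_{e_p}}h^i_{[e_p,\xi]}-L_{X^i_{[e_p,\xi]}}h^i_{e_p}\Big).
\]
By \eqref{eq-outer},
\begin{equation}\label{eq-outer2}
|\bar X^i_\xi|+\eta_i^{-1}|L_{\bar X^i_\xi}g|\le C_Ae^{\eps\ell/2}\quad\text{on }M .
\end{equation}
Since $\fg$ and $\fg'$ commute,
\begin{equation}\label{eq-barX}
\bar X^i_\xi\to\xi+\bar a(\xi)+\bar b(\xi),\qquad\bar a:\fg\to\fg,\quad\bar b:\fg\to\fg',\quad|\bar a|\le C\delta,\quad|\bar b|\le C\delta^2 .
\end{equation}
Moreover, $\eta_i^{-1}L_{\bar X^i_\xi}g$ converges to a tensor which differs by at most $C_A\delta e^{\eps\ell}$ from
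\[
\bar h_\xi:=-\sum_p\big(L_{e_p}h_{[e_p,\xi]}-L_{[e_p,\xi]}h_{e_p}\big).
\]
The tensor $\bar h_\xi$ is defined for all $t\in(-1,-1/A]$ and solves \eqref{eq-lich}. It has zero $G$-average, being a sum of Lie derivatives along $\fg$. By \eqref{eq-half}, $\|\bar h_\xi(-\frac12)\|\le C$. So Lemma \ref{lem-linear} applies to it.

\smallskip
\emph{Step 3: in case \textup{(ii)}, $\bar h_\xi$ is flat on $\fn$.}
Fix $t\in(-1,-1/A]$ and $\xi$. Let $\phi^i_s$ and $\phi_s$ be the flows of $X^i_\xi(t)$ and $X_\xi$. For each $s\in\R$,
\[
\eta_i^{-1}\big((\phi^i_s)^*g-g\big)\to h^{(s)}:=\int_0^s\phi_{s'}^*h_\xi\,ds'
\]
smoothly on compact sets. Let $\omega\in\fn_y$ be a unit bivector, and let $\omega_i\to\omega$ be given by Proposition \ref{prop-null} at the scales $|t|\tau_i$. The metric $(\phi^i_s)^*g$ has nonnegative curvature operator, and $\eta_i\ge\tau_i^{-3/4}$. Therefore
\[
\eta_i^{-1}\big(\Rm_{(\phi^i_s)^*g}-\Rm_g\big)(\omega_i,\omega_i)\ge-C_A\,\eta_i^{-1}\tau_i^{-4/5}\to0 .
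\]
In the limit, $\Rm'(h^{(s)})(\omega,\omega)\ge0$ for all $s$, of either sign. Differentiating at $s=0$ gives $\Rm'(h_\xi)(\omega,\omega)=0$. This holds for almost every $y$, and hence for all $y$. Since $\fn$ is $G$-invariant, $\bar h_\xi$ is flat on $\fn$ as well.

\smallskip
\emph{Step 4: the new fields.}
In case (ii), let $W_\xi$ be the field which Lemma \ref{lem-linear} assigns to $\bar h_\xi$. In case (i), let $W_\xi=0$. In both cases $|W_\xi|+|\nabla W_\xi|\le C_A$. Fix a large $L$, and let $\chi$ be a compactly supported cutoff function on $\cS$ with $|\nabla\chi|\le1$ and $\chi=1$ on $\{\ell\le L+1\}$. Define
\[
\hat X^i_\xi=\bar X^i_{\xi'}-\eta_i\,\chi\,W_{\xi'},\qquad\xi'=(1+\bar a)^{-1}\xi .
\]
The bound \eqref{eq-outer2} holds for $\hat X^i$ too, with a constant independent of $L$. So if $L$ is large in terms of $A$, then on $\{\ell\ge L\}$ condition (a) of Definition \ref{def-adm} holds at the new scale, and $|L_{\hat X^i_\xi}g|\le\frac12\eta_ie^{\eps\ell}$.

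On $\{\ell\le L\}$ we use the convergence to $\cS$. By \eqref{eq-barX}, $\hat X^i_\xi\to\xi+\bar b(\xi')$. In units of the new scale, the Killing field $\bar b(\xi')$ has length at most $C_A\delta^2(1+|x|)$. So (a) and (b) hold for large $i$, if $\delta$ is small in terms of $A$. By Step 2 and Lemma \ref{lem-linear},
\[
\limsup_{i\to\infty}\ \sup_{\{\ell\le L\}}\eta_i^{-1}e^{-\eps\ell}\,|L_{\hat X^i_\xi}g|\le
\begin{cases}CA^{\lambda_1}+C_A\delta&\text{in case (i)},\\ CA^{-\lambda_0}+C_A\delta&\text{in case (ii)}.\end{cases}
\]
Choose $A$ large and then $\delta_0$ small. As $\lambda_1<\frac12$, the two bounds are then less than $A^{1/2}$ and $\frac12$, respectively. So $\hat X^i$ has the required properties for large $i$, which is a contradiction. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $\delta\le\delta_0$, and let $e(\tau)$ be the infimum of the defects of the maps which are $\delta$-admissible at scale $\tau$. Transplant the fields $\xi$ by a $\tau$-chart and cut them off far out, where $e^{-\eps\ell}$ is small. This shows that $e(\tau)\to0$ as $\tau\to\infty$.

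Suppose that $e(\tau)>0$ for some $\tau$ so large that Proposition \ref{prop-improve} applies at all scales beyond $\tau$. Put $e_j=e(A^j\tau)$. By (i), $e_j\ge A^{-j/2}e_0$. Hence $e_j\ge(A^j\tau)^{-3/4}$ for all large $j$. By (ii), $e_{j+1}\ge2e_j$ for all large $j$. This contradicts $e_j\to0$. So $e(\tau)=0$ for all large $\tau$.

A minimizing sequence is locally bounded, by Definition \ref{def-adm}(a). Its weak limit consists of Killing fields of $g(-\tau)$ which satisfy (b). By forward and backward uniqueness \cite{CZ,Ko1}, the Killing algebra $\mathfrak i$ of $g(t)$ does not depend on $t$. Since $\delta$ is arbitrarily small, there are scales $\tau_i\to\infty$ and charts in which every $\xi\in\fg$ is a limit of elements of $\mathfrak i$.

Choose bases of $\mathfrak i$ which are orthonormal in $L^2(\{|x|\le1\})$ in these charts. A subsequence converges smoothly to a basis of an algebra $\mathfrak i_\infty\supset\fg$ of Killing fields on $\cS$, and the structure constants converge. Semisimple subalgebras are stable under small deformations of the ambient Lie algebra \cite{PR}. So there are homomorphisms $\fg\to\mathfrak i$ which converge to the inclusion $\fg\subset\mathfrak i_\infty$. They integrate to isometric actions of $\tilde G=\prod_j\mathrm{Spin}(k_j+1)$ on $M$, which converge on compact sets to the standard action on $\cS$.

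Let $\tilde H=\prod_j\mathrm{Spin}(k_j)$ be the stabilizer of a point $y\in\cS$. For the $i$-th action, the $\tilde H$-orbit of $y$ has diameter tending to zero. Its center of mass \cite{GK} is a point $y_i\to y$ fixed by $\tilde H$. The orbit maps $\tilde G/\tilde H\to M$ through $y_i$ converge in $C^1$ to an embedding, so they are embeddings for large $i$. The slice representations of $\tilde H$ at $y_i$ converge to the trivial one, so they are trivial for large $i$. Thus the orbit of $y_i$ is principal and equals $\tilde G/\tilde H=S^{k_1}\times\dots\times S^{k_q}$. The kernel of $\tilde G\to G$ acts trivially near this orbit, and hence on all of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-warped}]
The principal orbits fill an open dense set. At a point of such an orbit, the isotropy group $\prod_jSO(k_j)$ acts trivially on the normal space. On the tangent space it acts by the sum of the pairwise inequivalent, nontrivial irreducible representations $\R^{k_j}$. So its fixed point set is locally a totally geodesic submanifold $B$ orthogonal to the orbits, and Schur's lemma gives the stated form of $g$.

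The plane spanned by a unit vector $w\in TB$ and a vector tangent to $S^{k_j}$ has curvature $-\nabla^2\psi_j(w,w)/\psi_j$. A plane mixing $S^{k_i}$ and $S^{k_j}$ has curvature $-\langle\nabla\psi_i,\nabla\psi_j\rangle/(\psi_i\psi_j)$. Both are nonnegative. If they are positive, the vectors $\nabla\psi_j$ have pairwise negative inner products, so there are at most $\dim B+1$ of them.
\end{proof}

\appendix

\section{A priori bounds for the scalar curvature}

Let $N$ be a flow in $\cC$. Fix a base point, and let $\tau$ be the backward time measured from it. Let $\ell$ and $\nu_\tau$ be the reduced distance and the conjugate heat kernel measure based there.

\begin{lemma}\label{lem-A1}
We have $\int\ell\,d\nu_\tau\le n/2$ and $\int R^2\,d\nu_\tau\le C(n)\,\tau^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{eq-ell}, the function $\bar L=4\tau\ell$ satisfies $\Box\bar L\ge-2n$ and $|\nabla\bar L|^2\le12\bar L$. Hence $\Box\bar L^2\ge-(4n+24)\bar L$. The integrals of $\bar L$ and $\bar L^2$ against $\nu_\tau$ tend to zero as $\tau\to0$. Integrating the two differential inequalities gives
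\[
\int\bar L\,d\nu_\tau\le2n\tau,\qquad\int\bar L^2\,d\nu_\tau\le C\tau^2 .
\]
Now use $R\le3\bar L/(4\tau^2)$.
\end{proof}

\begin{lemma}\label{lem-A2}
Suppose that $N$ is simply connected, and let $R_a$ be the scalar curvature of a non-flat de Rham factor $N_a$. For every $\gamma>0$ there is $c>0$ such that $\nu_\tau(\{R_a<c/\tau\})\le\gamma$ for all large $\tau$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-A1}, the set $\{\ell>n/(2\gamma)\}$ has measure at most $\gamma$. So it suffices to bound $\tau R_a$ from below on its complement.

Suppose that $\tau_iR_a\to0$ at points of the complement, with $\tau_i\to\infty$. By \cite[11.2]{Pe1}, the rescalings about these points subconverge to a shrinking soliton. The reduced distance is additive under products, so the limit is a product of shrinking solitons, one for each factor. The limit of $N_a$ has vanishing scalar curvature at a point, so it is the Gaussian soliton. Then the reduced volume of $N_a$ tends to that of Euclidean space. By the rigidity in Perelman's monotonicity formula, $N_a$ is flat, a contradiction.
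\end{proof}

\begin{thebibliography}{DDSZ}

\bibitem[AC]{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations 23 (2005).

\bibitem[ABDS]{ABDS} S. Angenent, S. Brendle, P. Daskalopoulos and N. Sesum, \emph{Unique asymptotics of compact ancient solutions to three-dimensional Ricci flow}, Comm. Pure Appl. Math. 75 (2022).

\bibitem[BK1]{BK1} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).

\bibitem[BK2]{BK2} R. Bamler and B. Kleiner, \emph{On the rotational symmetry of 3-dimensional $\kappa$-solutions}, J. Reine Angew. Math. 779 (2021).

\bibitem[BL]{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

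\bibitem[Br]{Br} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).

\bibitem[BDNS]{BDNS} S. Brendle, P. Daskalopoulos, K. Naff and N. Sesum, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).

\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos and N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).

\bibitem[BN]{BN} S. Brendle and K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[DDSZ]{DDSZ} P. Daskalopoulos, W. Du, N. Sesum and Z. Zhao, \emph{Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow}, arXiv:2607.03383.

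\bibitem[DS]{DS} P. Daskalopoulos and N. Sesum, \emph{Uniqueness of ancient compact non-collapsed solutions to the 3-dimensional Ricci flow}, arXiv preprint, July 2019.

\bibitem[De]{De} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

\bibitem[Fa]{Fa} H. Fang, \emph{$O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.

\bibitem[GK]{GK} K. Grove and H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).

\bibitem[Ha]{Ha} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[Has]{Has} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, arXiv:2308.01448.

\bibitem[He]{He} A. G. Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.

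\bibitem[Ko1]{Ko1} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem[Ko2]{Ko2} B. Kotschwar, \emph{Ricci flow and the holonomy group}, J. Reine Angew. Math. 690 (2014).

\bibitem[Lai]{Lai} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).

\bibitem[MT]{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, 2007.

\bibitem[MW]{MW} O. Munteanu and J. Wang, \emph{Positively curved shrinking Ricci solitons are compact}, J. Differential Geom. 106 (2017).

\bibitem[PR]{PR} S. Page and R. W. Richardson, \emph{Stable subalgebras of Lie algebras and associative algebras}, Trans. Amer. Math. Soc. 127 (1967).

\bibitem[Pe1]{Pe1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

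\bibitem[Pe2]{Pe2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\end{thebibliography}

\end{document}
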